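\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{Def}{Definition}[section]
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Theorem}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Eins}{\mathbf{1}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\let\div=\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Well-posedness of NSE in $BMO^{-1}$ on Lipschitz domains]{Koch and Tataru's theorem for Navier-Stokes equations on Lipschitz domains}
\author{Claude}
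\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q30, 76D05, 76D07, 42B37}
\keywords{Navier-Stokes equations; Lipschitz domains; no-slip condition; tent spaces; Stokes semigroup.}

\begin{abstract}
We extend the bilinear estimate of Koch and Tataru, and with it global well-posedness for small data in $BMO^{-1}$, from $\R^n$ to bounded, exterior and graph Lipschitz domains in dimensions two and three, with the no-slip condition. In any dimension, the estimate holds on such a domain if and only if stationary Stokes flows obey a local $L^\infty$ bound up to the boundary. For every $n\ge4$ we construct a Lipschitz domain where this bound fails, so the range of dimensions is sharp.
\end{abstract}

\maketitle

\section{Introduction}

Koch and Tataru \cite{KT} proved that small data in $BMO^{-1}(\R^n)$ give rise to global solutions of the incompressible Navier-Stokes equations. Their theorem rests on one bilinear estimate. Auscher and Frey \cite{AF1} gave an operator theoretic proof of that estimate and named rough domains as a possible field of application. In \cite{AF2} they treated a model on $\R^n$ with rough coefficients and no pressure.

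We prove the estimate, in the same path space, on Lipschitz domains of $\R^2$ and $\R^3$ with the no-slip condition. In higher dimensions we characterise the Lipschitz domains on which it holds. They include half-spaces and domains with compact $C^1$ boundary, but for no $n\geq 4$ do they include all Lipschitz domains.

We are not aware of an earlier result for $BMO^{-1}$ data with the no-slip condition, even on a half-space. Well-posedness is known in smaller critical spaces, such as $\dot B^{-1+n/p}_{p,\infty}$ with finite $p$ on the half-space (see \cite{CJ} and its references) and $L^3$ on bounded Lipschitz domains of $\R^3$ \cite{T1}. The closest linear results are the $L^\infty$ estimates of Abe and Giga \cite{AG} for smooth domains, of Geng and Shen \cite{GS} for $C^1$ and planar Lipschitz domains, and of Shen \cite{Shen} for bounded Lipschitz domains of $\R^3$. These concern bounded solenoidal data. We need data in divergence form that are only locally square integrable, and we need spatial decay. From \cite{AG,GS} we take the idea of controlling the pressure through the Neumann problem, and from \cite{GS} the observation that only scales above that of the resolvent matter. The use of a non-local Caccioppoli inequality follows Tolksdorf's work on $\R^n$ \cite{T2}. The threshold between dimensions three and four is familiar from the biharmonic equation \cite{PV}, where the counterexamples are cones. Ours is a different construction.

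The system under study is
\begin{equation}\tag{NSE}\label{NSE}
\left\{\begin{array}{rll}
u_t+(u\cdot\nabla)u-\Delta u+\nabla p&=0,\quad \div u=0&\text{in }(0,\infty)\times\Omega,\\
u&=0&\text{on }(0,\infty)\times\partial\Omega,\\
u(0,\,.\,)&=u_0.
\end{array}\right.
\end{equation}
With $A$ the Stokes operator and $\Pb$ the Leray projection of $\Omega$, a mild solution is a solution of $u=e^{-tA}u_0-B_\Omega(u,u)$, where
\begin{equation}\label{defB}
B_\Omega(u,v)(t,\,.\,):=\int_0^te^{-(t-s)A}\Pb\div(u\otimes v)(s,\,.\,)\,ds.
\end{equation}
The arguments of \cite{KT,AF1} commute $\Pb$ with the Laplacian, which is impossible here. We show instead that $B_\Omega$ differs from the whole space operator by a boundary layer, and that this layer has a pointwise majorant in the path space.

\section{Main results}

By a \emph{Lipschitz domain} in $\R^n$, $n\ge2$, we mean either a connected open set with non-empty compact Lipschitz boundary (bounded or exterior), or the region above the graph of a Lipschitz function on $\R^{n-1}$. We write $\delta(x)=\dist(x,\partial\Omega)$ and extend functions on $\Omega$ by zero. Implicit constants may depend on $\Omega$, but do not change when $\Omega$ is dilated.

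Let $V=\{v\in H^1_0(\Omega)^n:\div v=0\}$. Then $\Pb$ is the orthogonal projection onto the $L^2$ closure of $V$, and $A$ is the self-adjoint operator given by the form $\int\nabla u:\nabla\bar v$ on $V$. On square integrable matrix fields we set
\[
S(t)=e^{-tA}\Pb\div:=-(\nabla e^{-tA}\Pb)^*.
\]
Thus \eqref{defB} converges in $L^2$ when $u,v$ are bounded with bounded support. For general $u,v$ it will be an absolutely convergent integral against the kernel of $S(t)$.

\begin{Def}
For $T\in(0,\infty]$, $\calE_T(\Omega)$ is the space of measurable functions on $(0,T)\times\Omega$ with finite norm
\[
\norm{u}_{\calE_T}=\norm{t^{1/2}u}_{\infty}+\sup_{x\in\R^n}\sup_{0<t<T}\Big(t^{-n/2}\int_0^t\int_{B(x,\sqrt t)}|u|^2\,dyds\Big)^{1/2}.
\]
The space $BMO^{-1}_\sigma(\Omega)$ consists of the functionals $u_0(\phi)=-\int F:\nabla\phi$ on the solenoidal test fields $C^\infty_{c,\sigma}(\Omega)$, with $F\in BMO(\R^n)^{n\times n}$. Its norm is the infimum of $\norm{F}_{BMO}$ over such representations.
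\end{Def}

So the data are the restrictions to $\Omega$ of $BMO^{-1}(\R^n)$ fields, taken modulo gradients. See \cite{BG} for the role of this quotient at another endpoint.

\begin{Def}
A \emph{Stokes flow} in a ball is a solenoidal field $u$, of class $H^1$ in the ball and zero off $\Omega$, such that $\int\nabla u:\nabla\phi=0$ for all $\phi\in V$ vanishing outside the ball. Put
\[
\Phi(u;x,r)=r^{-n/2}\big(\norm{u}_{L^2(B(x,r))}+r\norm{\nabla u}_{L^2(B(x,r))}\big).
\]
We say that $\Omega$ has property \eqref{S} if, for all $x\in\overline\Omega$, $r>0$ and all Stokes flows $u$ in $B(x,2r)$,
\begin{equation}\tag{S}\label{S}
\norm{u}_{L^\infty(B(x,r))}\lesssim\Phi(u;x,2r).
\end{equation}
\end{Def}

Let $B$ denote the operator \eqref{defB} for $\R^n$. It is continuous on $(\calE_T(\R^n))^n$ by \cite{KT,AF1}.

\begin{Theorem}\label{main}
Let $\Omega\subset\R^n$ be a Lipschitz domain.
\begin{enumerate}
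\item[(i)] Assume \eqref{S}. Then $B_\Omega$ is continuous from $(\calE_T(\Omega))^n\times(\calE_T(\Omega))^n$ to $(\calE_T(\Omega))^n$, uniformly in $T\in(0,\infty]$. Moreover, there is $\beta>0$ such that on $(0,T)\times\Omega$
\begin{equation}\label{layer}
|B_\Omega(u,v)-B(u,v)|(t,x)\lesssim t^{-1/2}\big(1+\delta(x)/\sqrt t\big)^{-\beta}\norm{u}_{\calE_T}\norm{v}_{\calE_T}.
\end{equation}
\item[(ii)] Conversely, if $\norm{B_\Omega(u,v)}_{\calE_\infty}\lesssim\norm{u}_{\calE_\infty}\norm{v}_{\calE_\infty}$ for all bounded $u,v$ with bounded support, then \eqref{S} holds.
\item[(iii)] Property \eqref{S} always holds if $n\le3$. It holds for all $n$ if $\Omega$ is a half-space or has compact $C^1$ boundary.
\item[(iv)] For every $n\ge4$ there is a Lipschitz domain without \eqref{S}.
\end{enumerate}
\end{Theorem}

We prove (i) now, using kernel bounds established in Section \ref{sec:tech}. Part (iii) is also proved there, and parts (ii) and (iv) in Section \ref{sec:opt}.

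\begin{proof}[Proof of Theorem \ref{main} (i)]
Extending $u,v$ by zero in time, we may take $T=\infty$. Normalise both norms to $1$. Then $\alpha=u\otimes v$ satisfies
\begin{equation}\label{alpha}
|\alpha(s,y)|\le s^{-1},\qquad\int_0^{r^2}\int_{B(z,r)}|\alpha|\,dyds\le r^n.
\end{equation}

\textbf{Step 1} (Kernel bounds).
Let $K^0_t$ be the kernel of $e^{t\Delta}\Pb\div$ on $\R^n$, so that $|K_t^0(z)|\lesssim(\sqrt t+|z|)^{-n-1}$. Put
\[
\omega_{t,x}(y)=\Big(1+\frac{|x-y|}{\sqrt t}\Big)^\beta,\qquad
N_{t,x}(F)=\sup_{z\in\R^n}\frac{t^{-n/4}\norm{F}_{L^2(B(z,\sqrt t))}}{\omega_{t,x}(z)}.
\]
By Proposition \ref{kernel}, for some $\beta\in(0,1)$ the kernel $K_t(x,y)$ of $S(t)$ satisfies
\begin{align}
\int_\Omega|K_t(x,y)||F(y)|\,dy&\lesssim t^{-1/2}N_{t,x}(F),\label{K1}\\
\int_\Omega\sup_{t/2\le\tau\le t}|K_\tau(x,y)|\,\omega_{t,x}(y)\mu(y)\,dy&\lesssim t^{-1/2},\label{K2}\\
|K_t(x,y)-K_t^0(x-y)|&\lesssim t^{-1/2}(\sqrt t/\ell)^\beta\ell^{-n}.\label{K3}
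\end{align}
In \eqref{K2}, $\mu\ge0$ is any function with $\int_{B(z,\rho)}\mu\lesssim\rho^n(1+\log(t/\rho^2))$ for all $z$ and all $\rho\le\sqrt t$. In \eqref{K3}, $\ell=\delta(x)/4\ge\sqrt t$ and $|x-y|<\ell$.

\textbf{Step 2} ($L^\infty$ estimate with decay).
We claim that
\begin{equation}\label{weighted}
\int_0^t\int_\Omega|K_{t-s}(x,y)||\alpha(s,y)|\,\omega_{t,x}(y)\,dyds\lesssim t^{-1/2}.
\end{equation}
For $s>t/2$, use $|\alpha|\le2/t$, $\omega_{t,x}\le\omega_{t-s,x}$, and \eqref{K1} with $F=\omega_{t-s,x}$. For $s<t/2$, use \eqref{K2} with $\mu=\int_0^{t/2}|\alpha|\,ds$. This function is admissible, as one sees from \eqref{alpha} by splitting the time integral at $\rho^2$.

\textbf{Step 3} (Comparison with the whole space).
If $\ell=\delta(x)/4<\sqrt t$, then \eqref{layer} follows from \eqref{weighted} and the bound for $B$. Let $\ell\ge\sqrt t$. The region $|y-x|\ge\ell$ contributes $O(t^{-1/2}(\sqrt t/\ell)^\beta)$ to $B_\Omega$ by \eqref{weighted}. It contributes $O(1/\ell)$ to $B$, by \eqref{alpha} on dyadic annuli. By \eqref{K3} and \eqref{alpha}, the remaining part of the difference is at most a constant times
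\[
\ell^{-n-\beta}\int_0^t(t-s)^{(\beta-1)/2}\norm{\alpha(s,\,.\,)}_{L^1(B(x,\ell))}\,ds\lesssim t^{-1/2}(\sqrt t/\ell)^\beta.
\]
This proves \eqref{layer}.

\textbf{Step 4} (Carleson estimate).
For all $x\in\R^n$ and $\rho,R>0$, a Lipschitz domain satisfies
\begin{equation}\label{G1}
|B(x,R)\cap\{\delta<\rho\}|\lesssim\rho R^{n-1}.
\end{equation}
Hence, for any $\beta>0$,
\[
\int_{B(x,R)}\int_0^{R^2}\Big(1+\frac{\delta(y)}{\sqrt t}\Big)^{-2\beta}\frac{dt}{t}dy\lesssim\int_{B(x,R)}\Big(1+\log_+\frac R{\delta(y)}\Big)dy\lesssim R^n.
\]
So the right side of \eqref{layer} belongs to $\calE_\infty(\Omega)$, as does $B(u,v)$.
\end{proof}

\begin{Theorem}\label{data}
Assume \eqref{S}. If $u_0\in BMO^{-1}_\sigma(\Omega)$ is represented by $F$, then $e^{-tA}u_0(x):=\int_\Omega K_t(x,y)F(y)\,dy$ does not depend on the choice of $F$, and
\[
\norm{e^{-tA}u_0}_{\calE_\infty}\lesssim\norm{u_0}_{BMO^{-1}_\sigma}.
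\]
There are $\eps,C>0$ such that, if $\norm{u_0}_{BMO^{-1}_\sigma}\le\eps$, then \eqref{NSE} has a unique global mild solution with $\norm{u}_{\calE_\infty}\le C\eps$. It depends Lipschitz continuously on $u_0$.
\end{Theorem}

\begin{proof}
Let $\norm{F}_{BMO}\le1$. The integral converges absolutely by \eqref{K1}.

Suppose first that $F$ represents $0$. By Proposition \ref{kernel}, each component of the integral equals $-\int F:\nabla v$ for some $v\in V$. With $n'=n/(n-1)$, Sobolev's inequality outside a ball and \eqref{K1} give
\[
\norm{v}_{L^{n'}(|y|>R)}\lesssim\norm{\nabla v}_{L^1(|y|>R)}=O(R^{-\beta}).
\]
Let $\chi_R$ be a standard cut-off between $B(0,R)$ and $B(0,2R)$. Put $v_R=\chi_Rv-\div^{-1}(v\cdot\nabla\chi_R)$, with the Bogovski\u{\i} operator recalled in Section \ref{sec:tech}. Then $v_R\in V$ has bounded support, so $\int F:\nabla v_R=0$ by density. Since $\norm{F}_{L^n(B(0,CR))}=O(R\log R)$, we get $\int\chi_RF:\nabla v=O(R^{-\beta}\log R)$. Thus the integral vanishes.

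In particular we may subtract constants from $F$. Subtracting its mean on $B(x,\sqrt t)$ and using \eqref{K1} gives $|e^{-tA}u_0|\lesssim t^{-1/2}$. If $\ell=\delta(x)/4\ge\sqrt t$, subtract instead its mean $c$ on $B(x,\ell)$. Since $BMO$ averages grow logarithmically, $N_{t,x}((F-c)\Eins_{B(x,\ell)^c})\lesssim(\sqrt t/\ell)^{\beta/2}$. Splitting as in Step 3, we obtain
\[
|e^{-tA}u_0(x)-K^0_t*F(x)|\lesssim t^{-1/2}(1+\delta(x)/\sqrt t)^{-\beta/2}.
\]
As $\norm{K_t^0*F}_{\calE_\infty}\lesssim1$ by \cite{KT}, Step 4 yields the linear estimate. The rest is the contraction principle.
\end{proof}

\section{Technical results}\label{sec:tech}

A bounded domain $D$ is a John domain if each of its points can be joined to a fixed centre by a curve along which the distance to $\partial D$ is at least a fixed multiple of the length travelled. On such a domain the divergence has a linear right inverse $\div_D^{-1}$. It maps mean zero functions in $L^q(D)$ to $W^{1,q}_0(D)^n$ for $1<q<\infty$, and preserves $C_c^\infty(D)$. Moreover $\norm{\nabla\div_D^{-1}\psi}_q\le C\norm{\psi}_q$, where $C$ depends only on $n$, $q$ and the John constant \cite{DRS}. If $\Omega$ is a Lipschitz domain, then for all $x\in\overline\Omega$ and $r>0$ there is a John domain $D(x,r)$, with uniform constants, such that
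\[
\Omega\cap B(x,r)\subset D(x,r)\subset\Omega\cap B(x,\Lambda r).
\]
One takes a ball, a graph cylinder, or the intersection of $\Omega$ with a large ball.

\begin{Lemma}\label{neumann}
There is $\gamma\in(0,1)$ with the following property. Let $x\in\overline\Omega$ and $0<\rho\le R$. Let $h\in H^1(\Omega\cap B(x,2R))$ satisfy $\int_\Omega\nabla h\cdot\nabla\zeta=-\int_\Omega\psi\zeta$ for all $\zeta\in C_c^\infty(B(x,2R))$. Put $J=\int_{\Omega\cap B(x,2R)}(|\nabla h|^2+R^2|\psi|^2)$. Then
\begin{align}
\int_{\Omega\cap B(x,R)\cap\{\delta<\rho\}}|\nabla h|^2&\lesssim(\rho/R)J,\label{N1}\\
\int_{\Omega\cap B(x,\rho)}|\nabla h|^2&\lesssim(\rho/R)^{n-2+2\gamma}J\qquad\text{if }\psi=0.\label{N2}
\end{align}
\end{Lemma}

\begin{proof}
Consider first the scales at which $\partial\Omega$ is a graph, and rescale to $R=1$. After flattening and even reflection, \eqref{N2} is De Giorgi's estimate.

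For \eqref{N1}, let $h_1$ be the Newtonian potential of $\psi\Eins_{B(x,2)}$. It is locally in $H^2$, so $\nabla h_1$ has $L^2$ traces on Lipschitz graphs. Cover the layer by graph cylinders, chosen by Fubini's theorem so that the integral of $|\nabla h|^2$ over the part of their boundary inside $\Omega$ is $O(J)$. In each cylinder $h-h_1$ is harmonic with $L^2$ Neumann data. By \cite{JK}, the non-tangential maximal function of its gradient is bounded in $L^2$ by these data. Integration over the vertical translates of the graph gives \eqref{N1}.

It remains to treat $\partial\Omega\subset B_1$, where $B_r=B(0,r)$. Radii below any fixed bound are handled by covering. If $\Omega$ is bounded and $R$ is large, then $\norm{\nabla h}_2\lesssim\norm{\psi}_2$ and both estimates follow.

If $\Omega$ is exterior, covering and interior estimates reduce matters to a solution in a large ball $B_R$, to be estimated in $B_{R/2}$. Extend $h$ across the obstacle with control of its gradient, and solve $\Delta h_0=\psi$ in $B_R$ with $h_0=h$ on $\partial B_R$. Testing with an extension of $(h-h_0)|_\Omega$ gives
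\[
\norm{\nabla(h-h_0)}_{L^2(\Omega\cap B_R)}\lesssim\norm{\nabla h_0}_{L^2(B_1)}.
\]
Interior $H^2$ estimates and traces on hyperplanes give $\int_{B_\rho}|\nabla h_0|^2\lesssim(\rho/R)J$. If $\psi=0$, we also have $|\nabla h_0|^2\lesssim R^{-n}J$ on $B_{3R/4}$. This proves both estimates for $\rho\ge1$. For $\rho<1$, combine them with the estimates at scale $1$.
\end{proof}

\begin{Lemma}\label{scales}
If $\partial\Omega$ is compact and \eqref{S} holds for small $r$, then it holds for all $r$.
\end{Lemma}

\begin{proof}
Let $\partial\Omega\subset B_1$. In a bounded domain, flows in large balls vanish. In an exterior domain it suffices, as above, to consider a flow in a large ball $B_R$ with $\Phi(u;0,R)=1$, and to show $\Phi(u;x,2)\lesssim1$ for $x\in B_{R/2}$.

Let $v$ solve the Stokes system in all of $B_R$ with $v=u$ on $\partial B_R$. In $B_{3R/4}$ we can write $v=\div\Psi$ with $\Psi$ antisymmetric, $\Psi(0)=0$ and $|\nabla\Psi|+R|\nabla^2\Psi|\lesssim1$. The field $u-v$ has least Dirichlet energy among the solenoidal fields in $H_0^1(B_R)^n$ that equal $-v$ off $\Omega$. We compare it with $-\div(\chi\Psi)$, where $\chi=1$ on $B_1$.

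For $n\ge3$, a fixed $\chi$ gives $\norm{\nabla(u-v)}_2\lesssim1$, and Sobolev's inequality concludes. For $n=2$, take $\chi=\chi_0(\log|y|/\log R)$ supported in $B_{\sqrt R}$. This gives $\norm{\nabla(u-v)}_2^2\lesssim1/\log R$. We conclude with the inequality $\norm{z}^2_{L^2(B(x,2))}\lesssim\log R\,\norm{\nabla z}_2^2$ for $z\in H_0^1(B_R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (iii)]
At scales where $\partial\Omega$ is a graph, Stokes flows satisfy
\[
r\norm{\nabla u}_{L^q(B(x,r))}\lesssim\norm{u}_{L^q(B(x,2r))}\qquad\text{for }2\le q<\tfrac{2n}{n-1}+\eps,
\]
where $\eps$ and the constant depend on the graph only through its Lipschitz constant \cite{BS,MW}. For $C^1$ boundaries this holds for all finite $q$ \cite{GSS}. Both statements are recorded in \cite[Lemma 2.2]{Shen}. In the listed cases we can therefore reach some $q>n$ by finitely many applications of Sobolev's inequality, which gives \eqref{S} at these scales. Lemma \ref{scales} covers the others.
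\end{proof}

The next estimate is the core of the paper. It does not use \eqref{S}. For $F\in L^2$ and $\lambda\neq0$ with $|\arg\lambda|\le3\pi/4$, let $u=R_\lambda F\in V$ solve
\begin{equation}\label{res}
\lambda\int u\cdot\bar\phi+\int(\nabla u+F):\nabla\bar\phi=0\qquad(\phi\in V).
\end{equation}

\begin{Prop}\label{resolvent}
Let $\Omega$ be a Lipschitz domain and $\beta=\gamma/2$. For $|\lambda|=1$ and $x\in\overline\Omega$,
\[
\norm{R_\lambda F}_{H^1(B(x,1))}\lesssim N_{1,x}(F).
\]
\end{Prop}

\begin{proof}
Write $e=|u|+|\nabla u|$, $[g]=\sup_z\norm{g}_{L^2(B(z,1))}$ and $E(R)=R^{-n/2}\norm{e}_{L^2(B(x,R))}$. Let $R_*\gg\Lambda$ be a constant to be fixed. In Steps 1 to 3 we assume that $F=0$ on $B(x,L)$ and that $R_*\le R\le L/2$.

\textbf{Step 1} (A Neumann problem).
Let $\eta$ be a standard cut-off between $B(x,R)$ and $B(x,2R)$. Put
\[
m=\norm{\eta u}_2,\quad\psi=\div(\eta^2u),\quad R_k=2^kR,\quad m_k=2^{-k(n/2-1+\gamma)}m.
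\]
Then $\norm{\psi}_2\lesssim m/R$. Let $Q$ be the orthogonal projection onto the closure in $L^2(\Omega)^n$ of $\nabla C_c^\infty(\R^n)$, and put $\nabla h=Q(\eta^2u)$. Then $h$ solves the Neumann problem of Lemma \ref{neumann} in every ball, and $\nabla h$ is orthogonal to $u$.

If $g$ vanishes on $B(x,R_k/2)$, then $Qg$ is there the gradient of a solution with zero data. So \eqref{N2} gives $|\langle\nabla h,g\rangle|=|\langle\eta^2u,Qg\rangle|\lesssim m_k\norm{g}_2$. By duality,
\[
\norm{\nabla h}_{L^2(\Omega\setminus B(x,R_k/2))}\lesssim m_k.
\]
Let $A_0=\Omega\cap B(x,4R)$ and $A_k=\Omega\cap B(x,4R_k)\setminus B(x,2R_k)$ for $k\geq1$. Let $A_k^*$ be the $R_k$-neighbourhood of $A_k$ in $\Omega$. By \eqref{N1} and covering,
\begin{equation}\label{hlayer}
\int_{A_k^*\cap\{\delta<\rho\}}|\nabla h|^2\lesssim\frac{\rho}{R_k}m_k^2,\qquad\int_{A_k^*}\big(|\nabla h|^2+R_k^2|\psi|^2\big)\lesssim m_k^2.
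\end{equation}

\textbf{Step 2} (Boundary correction).
Let $(\phi_j)$ be a partition of unity subordinate to balls $B(z_j,1)$ of bounded overlap, with $|\nabla\phi_j|\lesssim1$. We keep the balls that meet $\Omega$. If $\delta(z_j)\ge2$, put $w_j=\phi_j\nabla h$. Otherwise pick $z_j'\in\partial\Omega\cap B(z_j,2)$ and put
\[
w_j=\div^{-1}_{D(z_j',3)}(\phi_j\psi+\nabla\phi_j\cdot\nabla h).
\]
The argument has mean zero by the Neumann condition. The sum $w=\sum w_j$ lies in $H^1_0(\Omega)^n$, satisfies $\div w=\psi$, and equals $\nabla h$ where $\delta>3\Lambda$. Set
\[
b=|w-\nabla h|+|\nabla w|+R^{-1}|\eta u|.
\]
For dyadic $\rho\in[1,R_k]$, let $A_{k,\rho}$ be the part of $A_k$ where $\min(\max(\delta,1),R_k)\in[\rho,2\rho)$. Use the bound for $\div^{-1}$ when $\rho\lesssim\Lambda$, and interior $H^2$ estimates on balls of radius $\rho/8$ otherwise. With \eqref{hlayer} this gives
\[
\norm{b}_{L^2(A_{k,\rho})}\lesssim(\rho R_k)^{-1/2}m_k.
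\]
By \eqref{G1}, $A_{k,\rho}$ is covered by $O(\rho R_k^{n-1})$ unit balls. Summing over $\rho$, we find for any $g$
\begin{equation}\label{bg}
\int_{A_k}b|g|\lesssim2^{-k\gamma}R^{n/2-1}m\,\min\big\{R_k^{(1-n)/2}\norm{g}_{L^2(A_k)},\ [g]\log R_k\big\}.
\end{equation}

\textbf{Step 3} (Non-local Caccioppoli inequality).
Test \eqref{res} with $\eta^2u-w\in V$. Since $u\perp\nabla h$ and $\eta F=0$, we obtain $\norm{\eta e}_2^2\lesssim\int b(e+|F|)$. Use the first bound in \eqref{bg} when $8R_k\le L$ and the second one otherwise. As $m\le\norm{\eta e}_2$, it follows that
\[
RE(R)\lesssim\sum_{8R_k\le L}2^{-k\gamma}R_k^{1/2}E(4R_k)+(R/L)^\gamma\log L\,([e]+[F]).
\]
For $\Theta=\sup_{R_*\le R\le L/2}R^{1-\gamma}E(R)$, this says
\[
\Theta\lesssim R_*^{-1/2}\Theta+L^{-\gamma}\log L\,([e]+[F]).
\]
Fix $R_*$ so large that the first term is absorbed. Then, for $L\ge2R_*$,
\begin{equation}\label{far}
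\norm{e}_{L^2(B(x,1))}\lesssim L^{-\gamma}\log L\,([e]+[F])\qquad\text{if }F=0\text{ on }B(x,L).
\end{equation}

\textbf{Step 4} (Conclusion).
For general $F$, apply the energy inequality to $F\Eins_{B(x,L)}$ and \eqref{far} to the rest. Taking the supremum over $x$ gives
\[
[e]\lesssim L^{n/2}[F]+L^{-\gamma}\log L\,[e].
\]
Here $[e]$ is finite, so a large $L$ yields $[e]\lesssim[F]$. Hence $[e]$ may be dropped from \eqref{far}. Finally, split $F$ along dyadic annuli around $x$. The $j$-th piece has $[F_j]\lesssim2^{j\beta}N_{1,x}(F)$, and the resulting series converges because $\beta<\gamma$.
\end{proof}

\begin{Prop}\label{kernel}
The operator $S(t)$ has a kernel $K_t(x,y)$. For fixed $t$ and $x$, each component of $S(t)F(x)$ has the form $-\int F:\nabla v$ with $v\in V$. If \eqref{S} holds, then \eqref{K1}, \eqref{K2} and \eqref{K3} hold.
\end{Prop}

\begin{proof}
By interior regularity, each component of $f\mapsto e^{-\tau A}f(x)$ is a bounded functional on the range of $\Pb$. It is represented by some $v(\tau)$, and $v(t)=e^{-(t-\tau)A}v(\tau)\in V$ for $t>\tau$. This gives the first two statements. Since $v$ solves the non-stationary Stokes system, whose pressure is harmonic,
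\begin{equation}\label{biharm}
\Delta_y^2K_t(x,y)=\Delta_y\partial_tK_t(x,y).
\end{equation}
For \eqref{K1} and \eqref{K2} we rescale to $t=1$.

\textbf{Step 1} (Proof of \eqref{K1}).
Let $F\in L^2$ with $N_{1,x}(F)=1$, and put $u_k=\partial_t^kS(t)F|_{t=1}$. Rescale Proposition \ref{resolvent} and cover $\Omega\cap B(x,1)$ by balls of radius $|\lambda|^{-1/2}$. This gives $\norm{R_\lambda F}_{H^1(B(x,1))}\lesssim|\lambda|^{n/4}$ for $|\lambda|\ge1$. Now $u_k=\frac1{2\pi i}\int\lambda^ke^\lambda R_\lambda F\,d\lambda$ along the boundary of $\{|\lambda|>1,\ |\arg\lambda|<3\pi/4\}$. Hence $\norm{u_k}_{H^1(B(x,1))}\le C_k$. Also $Au_k=-u_{k+1}$.

Put $B^j=B(x,2^{-j})$ and $a_k(j)=2^{jn/2}\norm{u_k}_{L^2(B^j)}$. Let $z_j$ be the variational solution of the Stokes system with force $-u_{k+1}$ among the fields of $V$ vanishing outside $B^j$. Poincar\'e's inequality gives $\Phi(z_j;x,2^{-j})\lesssim4^{-j}a_{k+1}(j)$. The field $u_k-z_0$ is a Stokes flow in $B^0$, and $z_j-z_{j+1}$ is one in $B^{j+1}$. Applying \eqref{S} to these terms in
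\[
u_k=(u_k-z_0)+\sum_{j<J}(z_j-z_{j+1})+z_J,
\]
we get
\[
a_k(J+1)\lesssim C_k+\sum_{j\le J}4^{-j}a_{k+1}(j).
\]
If $a_k(j)=O(2^{j\nu})$ for every $k$, the same is therefore true with $\max(\nu-1,0)$ in place of $\nu$. Starting from $\nu=n/2$, we reach $\nu=0$ in finitely many steps. Thus
\begin{equation}\label{point}
|t^k\partial_t^kS(t)F(x)|\le C_k't^{-1/2}N_{t,x}(F).
\end{equation}
A choice of signs and monotone convergence give \eqref{K1}.

\textbf{Step 2} (Proof of \eqref{K2}).
Let $Q$ run over the unit lattice cubes, and let $\omega_Q$ be the value of $\omega_{1,x}$ at the centre of $Q$. The dual form of \eqref{point} is $\sum_Q\omega_Q\norm{\partial_\tau^kK_\tau(x,\,.\,)}_{L^2(Q)}\lesssim C_k'$ for $\frac12\le\tau\le1$. Put
\[
M(y)=\sum_{k\le n}\sup_{1/2\le\tau\le1}|\partial_\tau^kK_\tau(x,y)|\lesssim\sum_{k\le n+1}\int_{1/2}^1|\partial^k_\tau K_\tau(x,y)|\,d\tau.
\]
By Minkowski's inequality, $\sum_Q\omega_Q\norm{M}_{L^2(3Q)}\lesssim1$.

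Cover $\Omega$ by balls $B_i=B(y_i,\rho_i)$ with $\rho_i=\frac14\min(\delta(y_i),1)$, whose doubles have bounded overlap. Iterating interior elliptic estimates in \eqref{biharm} gives
\[
\sup_\tau\sup_{B_i}|K_\tau(x,\,.\,)|\lesssim\rho_i^{-n/2}\norm{M}_{L^2(2B_i)}.
\]
The balls with $y_i\in Q$ therefore contribute to \eqref{K2} at most a constant times
\[
\omega_Q\norm{M}_{L^2(3Q)}\Big(\int_{3Q}\big(1+\log_+^2(1/\delta)\big)\Big)^{1/2}.
\]
The last factor is bounded, by \eqref{G1}.

\textbf{Step 3} (Proof of \eqref{K3}).
Let $F\in C_c^\infty(B(x,\ell))$ with $\norm{F}_1=1$, and let $f=\div F$. Put $\Psi_{ij}(t)=e^{t\Delta}\Delta^{-1}(\partial_jf_i-\partial_if_j)$. Then $\Psi$ is antisymmetric and $\div\Psi(t)=K_t^0*F$. Moreover $\int\Psi(0):\nabla\phi=\int F:\nabla\phi$ for $\phi\in V$. Outside $B(x,2\ell)$, the Oseen kernel bounds give $|\Psi|+\ell|\nabla\Psi|\lesssim\ell^{-n}$.

Let $\eta$ be a standard cut-off between $B(x,2\ell)$ and $B(x,3\ell)$. The field $U=\div(\eta\Psi)$ belongs to $C^\infty_{c,\sigma}(\Omega)$ at each time. It solves $(\partial_t-\Delta)U=-\div G$, where $G=2\nabla\eta\cdot\nabla\Psi+\Psi\Delta\eta=O(\ell^{-n-2})$. By Duhamel's formula,
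\[
S(t)F=U(t)+S(t)\big((1-\eta)\Psi(0)\big)+\int_0^tS(t-\tau)G(\tau)\,d\tau.
\]
At $x$ the first term equals $K_t^0*F(x)$. By \eqref{K1}, the second is $O(t^{-1/2}(\sqrt t/\ell)^\beta\ell^{-n})$ and the third is $O(t^{1/2}\ell^{-n-2})$.
\end{proof}

\section{Optimality}\label{sec:opt}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Let $F$ be bounded with bounded support. Write it as a sum of $n$ tensor products, and apply the hypothesis to factors that are constant in time on $(0,t)$ and zero afterwards. This gives $\norm{\int_0^tS(\tau)F\,d\tau}_\infty\lesssim\sqrt t\norm{F}_\infty$. By Laplace transform,
\begin{equation}\label{Rinfty}
\norm{R_\lambda F}_\infty\lesssim\lambda^{-1/2}\norm{F}_\infty\qquad(\lambda>0).
\end{equation}

By Lemma \ref{scales}, interior estimates and covering, it suffices to bound flows near a boundary point, at a scale where $\Omega$ is given by $y_n>\varphi(y')$. Rescale so that the flow $u$ and the chart are defined well beyond $Z_4$, where $Z_s=\{|y'|<s,\ 0<y_n-\varphi(y')<s\}$.

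For bounded $f$ supported in $Z_{1/2}$, let $v=(1+A)^{-1}\Pb f$. Duality in \eqref{Rinfty} and interpolation with the energy inequality give $\norm{\nabla v}_{q'}\lesssim\norm{f}_{q'}$ for $2\le q\le\infty$. Hence
\[
\norm{v}_{p'}\lesssim\norm{f}_{q'}\qquad\text{for }q>2,\quad 1/p=1/q+1/n.
\]
On small balls away from $Z_{1/2}$, test the equation for $v$ with $\eta^2v-\div^{-1}(v\cdot\nabla\eta^2)$ and use Nash's inequality. For each $\eps>0$ this gives
\[
\norm{\nabla v}_{L^2(B(y,s))}\le\eps\norm{\nabla v}_{L^2(B(y,2\Lambda s))}+C_\eps s^{-1-n/2}\norm{v}_{L^1(B(y,2\Lambda s))}.
\]
The usual absorption lemma (see \cite{GM}) removes the first term on the right. With the case $q=\infty$ above, we obtain $\norm{v}_{H^1(Z_4\setminus Z_1)}\lesssim\norm{f}_1$.

Let $C_sv=\eta v-\div^{-1}(v\cdot\nabla\eta)$, where $\eta$ is now a cut-off between $Z_s$ and $Z_{2s}$, and $\div^{-1}$ is taken on $Z_{2s}\setminus\overline{Z_s}$. Test the equation for $v$ with $C_2u$, and the equation for $u$ with $C_1v$. Then
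\[
\int u\cdot f=\int C_2u\cdot v+\int\nabla C_2u:\nabla(v-C_1v).
\]
Since $v-C_1v$ vanishes on $Z_1$, duality gives
\[
\norm{u}_{L^q(Z_{1/2})}\lesssim\norm{u}_{L^p(Z_1)}+\norm{u}_{H^1(Z_4)}.
\]
Apply this on nested cylinders with $q=\infty,n,n/2,\dots$, until $p\le2$. This proves \eqref{S}.
\end{proof}

The proof of (iv) has two parts. We first find an obstacle in $\R^3$ past which a uniform stream is somewhere faster than at infinity. It collects the stagnation pressure on many tiny spheres and discharges it through a single opening. We then place shrinking copies of this obstacle, as thin vertical pillars, under a Lipschitz graph in $\R^4$. Each copy multiplies the velocity by a factor larger than one.

Both parts use the next two lemmas. In them $n\in\{3,4\}$, $x'$ denotes the first three coordinates, $B_r=B(0,r)$ and $\Phi(u,r)=\Phi(u;0,r)$. Flows refer to the complement of a closed set $E$ with Lipschitz boundary. With $\capa$ the Newtonian capacity in $\R^3$, put
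\[
\kappa(r)=\big(r^{-1}\capa\{x':x\in E,\ |x|\le r\}\big)^{1/4}.
\]
We assume that
\begin{equation}\tag{J}\label{J}
\text{for $s\le r\le R$, some John domain lies between $B_r\setminus E$ and $B_{\Lambda r}\setminus E$.}
\end{equation}
Constants may depend on $\Lambda$ and on the John constant, but not on the Lipschitz character of $E$.

\begin{Lemma}\label{thin}
Let $u$ be a Stokes flow in $B_R$, let $a(r)$ be its mean on $B_r$, and let $g(r)=r^{1-n/2}\norm{\nabla u}_{L^2(B_r)}$. There is $\theta\le1/16$ such that, for $s/\theta\le r\le R$,
\begin{equation}\label{rec}
\begin{gathered}
g(\theta r)\le\theta^{1/4}g(r)+C\kappa(r)\Phi(u,r),\\
|a(\theta r)-a(r)|+\Phi(u-a(r),r)\le Cg(r).
\end{gathered}
\end{equation}
If moreover $\kappa(r)\lesssim(s/r)^{1/4}$ for $s\le r\le R$, then for these $r$
\begin{equation}\label{neck}
\Phi\big(u-a(\sqrt{sR}),r\big)\lesssim\big((r/R)^{1/4}+(s/r)^{1/4}\big)\Phi(u,R),\qquad\Phi(u,r)\lesssim\Phi(u,R).
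\end{equation}
\end{Lemma}

\begin{proof}
The second line of \eqref{rec} is Poincar\'e's inequality. For the first, rescale to $r=\Lambda$, write $\kappa=\kappa(\Lambda)$, and normalise $\Phi(u,\Lambda)=1$. By \eqref{J}, $u$ has a pressure with $\norm{p}_{L^2(B_1\setminus E)}\lesssim1$. Let $(v,\pi)$ solve the Stokes system in all of $B_1$ with $v=u$ on $\partial B_1$, and put $z=u-v$.

Choose $\chi\in C_c^\infty(\R^3)$ with $\chi(x')=1$ near $E\cap\overline{B_1}$ and $\norm{\nabla\chi}_2+\norm{\chi}_6\lesssim\kappa^2$. The Sobolev embeddings in the variable $x'$ give $\norm{\chi\phi}_{H^1}\lesssim\kappa^2\norm{\phi}_{H^2}$ on $B_1$. Let $\phi\in H^2\cap H^1_0(B_1)$ solve the Stokes system with force $z$. Testing the equation for $u$ with $(1-\chi)\phi$, we get
\[
\norm{z}_2^2=\int\nabla u:\nabla\phi=\int\nabla u:\nabla(\chi\phi)-\int p\div(\chi\phi)\lesssim\kappa^2\norm{z}_2.
\]
Next, let $\zeta$ be a cut-off between $B_{1/2}$ and $B_{3/4}$. Test the equation for $(z,p-\pi)$ with $\zeta^2(z+\chi v)$, which vanishes on $E$. This gives
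\[
\norm{\zeta\nabla z}_2^2\lesssim\norm{z}_2+\norm{\chi\zeta^2v}_{H^1}\lesssim\kappa^2.
\]
Since $|\nabla v|\lesssim g(\Lambda)$ on $B_{1/2}$, we obtain $g(\theta\Lambda)\le C\theta g(\Lambda)+C_\theta\kappa$. Now fix $\theta$ small.

For \eqref{neck}, let $\Phi^*$ be the maximum of $\Phi(u,r)$ over the radii $r=\theta^kR\ge Ls$. Iterating \eqref{rec} gives, for these radii,
\[
g(r)\lesssim(r/R)^{1/4}\Phi(u,R)+(s/r)^{1/4}\Phi^*.
\]
Summing the increments of $a$ gives $\Phi^*\lesssim\Phi(u,R)+L^{-1/4}\Phi^*$. Fix $L$ large and absorb the last term. Summing the increments between $r$ and $\sqrt{sR}$ then yields \eqref{neck}. Any other radius in $[s,R]$ is comparable to one of those treated.
\end{proof}

An \emph{obstacle} is a compact set $X\subset\R^3$ with connected complement. The flow past $X$ with velocity $e$ at infinity is the minimiser of the Dirichlet energy in the $\dot H^1$ closure of the smooth solenoidal fields that vanish near $X$ and equal $e$ near infinity. We write it as $W_X(y)e$. For a smooth obstacle, put $E_\infty=X$ and $\calW=W_X$ if $n=3$. If $n=4$, put
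\[
E_\infty=X\times\R,\qquad\calW(x)=\diag\big(W_X(x'),w_X(x')\big),
\]
where $w_X$ is harmonic off $X$, zero on $X$, and tends to $1$ at infinity. In both cases the columns of $\calW$ are Stokes flows for $E_\infty$, and $\Phi(\calW-I,r)\to0$ as $r\to\infty$.

\begin{Lemma}\label{blowup}
Let $E_k,u_k,R_k$ satisfy the hypotheses of \eqref{neck} uniformly, with $s=1$, $R_k\to\infty$ and $\Phi(u_k,R_k)\lesssim1$. Suppose that, on each bounded set, $E_k$ eventually contains $E_\infty$ and lies within distance $o(1)$ of the union of $E_\infty$ and a fixed line. If the means of $u_k$ on $B_{\sqrt{R_k}}$ tend to $a$, then $u_k\to\calW a$ weakly in $H^1_{\rm loc}$.
\end{Lemma}

\begin{proof}
By \eqref{neck} and \eqref{J}, the $u_k$ are locally bounded in $H^1$ and their pressures in $L^2$. Lines have zero capacity, so any weak limit $u$ is a Stokes flow for $E_\infty$. It satisfies $\Phi(u-a,r)\lesssim r^{-1/4}$ for $r\geq1$. Apply \eqref{neck} for the set $E_\infty$. It gives $\Phi(u-\calW a,r)\lesssim\Phi(u-\calW a,R)$, and the right side tends to $0$ as $R\to\infty$.
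\end{proof}

\begin{Prop}\label{overshoot}
There are smooth obstacles $X\subset\R^3$ for which $\sup|W_Xe_1|$ is arbitrarily large.
\end{Prop}

\begin{proof}
It suffices to find obstacles that are not necessarily smooth. Indeed, if the complement of $X$ is exhausted by smooth exterior domains, the minimisers converge in $\dot H^1$. We shall choose, in this order, a small absolute constant $\eta$, a small $\sigma>0$, a small ratio $h/b$, and a large integer $J$. Constants without a subscript are absolute.

\textbf{Step 1} (A tree).
At stage $j$, the construction of the middle-half Cantor set has $2^j$ intervals of length $4^{-j}$. For $0\le j\le J$, take the points $(c,4^{-j},0)$, with $c$ the centre of such an interval, as the vertices of generation $j$ of a binary tree. Let $\calT$ be the union of the following closed sets:
\begin{itemize}
\item the $e^{-1/\sigma}4^{-j}$-neighbourhood of each edge joining generations $j-1$ and $j$;
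\item the ball of radius $\sigma$ around the root;
\item the balls of radius $b=\sigma4^{-J}$ around the $2^J$ leaves $x_i$, which we call heads.
\end{itemize}
The interior of $\calT$ is a John domain with constant depending only on $\sigma$, as one sees by following the edges to the root.

The complement satisfies \eqref{J} around each leaf, for all $r\geq b$, with absolute constants. Indeed, adjacent edges meet at fixed angles, and other edges are separated in proportion to their length. So a John curve can step away from the nearest piece, and then move away from the plane $\{y_3=0\}$. The two sides of this plane are joined through the half-space below the heads in the direction $y_2$, which does not meet $\calT$. For the same reason $B_{10}\setminus\calT$ is a John domain with an absolute constant.

A tube of length $l$ and radius $\eps l$ has capacity $O(l/\log(1/\eps))$. So each piece of generation $j$ has capacity $O(\sigma4^{-j})$. For $r\ge4^{-J}$, the ball $B(x_i,r)$ meets only generations with $4^{-j}\lesssim r$, and $O((4^jr)^{1/2})$ pieces of each. Hence
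\begin{equation}\label{cap}
\capa\big(\calT\cap\overline{B(x_i,r)}\big)\lesssim\sigma r+b\qquad(r>0).
\end{equation}

\textbf{Step 2} (The stream reaches the heads).
Let $U=W_\calT e_1$, with pressure $p$ vanishing at infinity. Compare $U$ with $(1-\chi)e_1+\div^{-1}_{B_{10}\setminus\calT}\partial_1\chi$, where $\chi$ is a capacitary cut-off for $\calT$. This shows that $\norm{\nabla U}_2^2\lesssim\sigma$.

Apply Lemma \ref{thin} with centre $x_i$, starting at $r=10$. By \eqref{cap}, $\kappa(r)\lesssim\sigma^{1/8}$ down to $r=\sqrt\sigma4^{-J}$. For small $\sigma$, induction in \eqref{rec} gives $g(r)\lesssim\sigma^{1/8}|a(r)|$ on this range. So $|a(r)|$ changes by a factor $1+O(\sigma^{1/8})$ at each step. Put $a_i=a(\sqrt\sigma4^{-J})$ and $\nu=C\sigma^{1/8}$. Note that $\sigma^\nu\to1$ as $\sigma\to0$. Using also \eqref{neck} for $b\le r\le4^{-J}$, we get
\begin{equation}\label{ai}
4^{-\nu J}\lesssim|a_i|\lesssim4^{\nu J},\qquad\Phi(U;x_i,r)\lesssim|a_i|(1+4^Jr)^{\nu}\quad(r\ge b).
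\end{equation}
We require $\nu<1/6$.

Rescale a head to the unit ball and divide $U$ by $|a_i|$. By Lemma \ref{blowup}, as $\sigma\to0$ the result approaches Stokes' flow past a sphere with velocity $e=a_i/|a_i|$ at infinity, uniformly in $i$ and $J$. The convergence is smooth up to the sphere, away from the attached edge. That flow has pressure $-\frac32e\cdot y/|y|^3$, and its gradient vanishes at $y=\pm e$.

No additive constant is lost in the pressure. Indeed, \eqref{ai} and interior estimates give $|\nabla p(x_i+re_3)|\lesssim r^{-2}|a_i|(r/b)^{1/2}$ for $r\ge4b$. Hence $b|p(x_i+Lbe_3)|\lesssim L^{-1/2}|a_i|$ for $L\geq4$.

Of the two points $x_i\pm be$, let $y_i$ be one lying in the closed hemisphere opposite to the edge. Let $\Sigma_i$ be the open spherical cap of radius $h$ around $y_i$. If $\sigma$ and $h/b$ are small enough in terms of $\eta$, then for a suitable sign
\[
|\nabla U|+\big|p\mp\tfrac32|a_i|/b\big|\le\eta|a_i|/b\qquad\text{on }\Sigma_i.
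\]
By \eqref{ai} and the pigeonhole principle, there are $N\ge c_\eta2^J/J$ heads, numbered $1,\dots,N$, and a number $p_*$ such that
\begin{equation}\label{pitot}
|\nabla U|+|p-p_*|\le C\eta|p_*|\quad\text{on }\Sigma_1,\dots,\Sigma_N,\qquad b|p_*|\gtrsim4^{-\nu J}.
\end{equation}

\textbf{Step 3} (Opening the tree).
Let $\Sigma_0$ be an open cap of radius $\ell=N^{1/3}b$ on the root sphere, facing away from the edges. For large $J$ we have $\ell\ll\sigma$. On $\Sigma_0$, local regularity gives $|\nabla U|+|p|\le C_\sigma$. Our obstacle is the perforated surface
\[
X=\partial\calT\setminus(\Sigma_0\cup\Sigma_1\cup\dots\cup\Sigma_N).
\]
Let $V_X$ be the $\dot H^1$ closure of $C^\infty_{c,\sigma}(\R^3\setminus X)$. For $w\in V_X$ let $\calF(w)$ be the flux out of $\calT$ through $\Sigma_0$. It equals the total flux into $\calT$ through the other caps. Let $w_*$ have least energy subject to $\calF(w_*)=1$. We claim that
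\begin{equation}\label{resist}
\norm{\nabla w_*}_2^2\le\frac{C}{Nh^3}+\frac{C_\sigma}{Nb^3}\le\frac{2C}{Nh^3},
\end{equation}
where the second inequality is our choice of $h/b$.

To see the first, place at each $y_i$ a smooth bump field, supported in $B(y_i,h/2)$ and solenoidal near $\Sigma_i$, with inward flux $1/N$. Its energy is $O(N^{-2}h^{-3})$. Place a similar field at $\Sigma_0$, with outward flux $1$ and energy $O(\ell^{-3})$. The divergence of their sum has integral zero on each side of $\partial\calT$. Outside, remove it with $\div^{-1}_{B_{10}\setminus\calT}$. Inside, first use $\div^{-1}$ on each head to replace it by a bump of width $b$. These operations have absolute constants. The remaining divergence has squared $L^2$ norm $O(N^{-1}b^{-3})$, and we remove it with $\div^{-1}$ on the interior of $\calT$. This proves \eqref{resist}.

We have $W_Xe_1=U+z$, where $z\in V_X$ and $\int\nabla(U+z):\nabla w=0$ for all $w\in V_X$. The minimality of $w_*$ and integration by parts outside $\calT$ give
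\[
\calF(z)\norm{\nabla w_*}_2^2=\int\nabla z:\nabla w_*=\sum_{i=0}^N\int_{\Sigma_i}(p\mathbf n-\partial_{\mathbf n}U)\cdot w_*,
\]
where the normal $\mathbf n$ points into $\calT$. Since $w_*$ vanishes on the sphere around each cap, the trace and Poincar\'e inequalities and \eqref{resist} yield
\[
\sum_{i\ge1}\int_{\Sigma_i}|w_*|\lesssim(Nh^3)^{1/2}\norm{\nabla w_*}_2\lesssim1,\qquad
\int_{\Sigma_0}|w_*|\lesssim\ell^{3/2}\norm{\nabla w_*}_2\le C_\sigma.
\]
By \eqref{pitot}, the sum over the caps thus differs from $p_*$ by at most $C\eta|p_*|+C_\sigma$. We choose $\eta$ so that $C\eta\le1/4$. Since $|p_*|\to\infty$ with $J$, we get $|\calF(z)|\gtrsim|p_*|Nh^3$ for large $J$. As $U=0$ on $\Sigma_0$,
\[
\sup_{\Sigma_0}|W_Xe_1|\gtrsim\frac{|p_*|Nh^3}{\ell^2}\ge c_\sigma N^{1/3}b|p_*|\ge c_\sigma'J^{-1/3}2^{J/3}4^{-\nu J}.
\]
This tends to infinity with $J$, because $\nu<1/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (iv)]
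We construct a graph domain in $\R^4$ with a Stokes flow that is unbounded near $0$. Its product with $\R^{n-4}$ covers $n>4$.

\textbf{Step 1} (The domain).
By Proposition \ref{overshoot}, a translation and a dilation, there is a smooth obstacle $X\subset\{2c<|y|<1\}$, with $c>0$, such that $\tau=\norm{W_X(0)}>1$. Write $\calW(0)=OP$, with $O$ orthogonal, $Oe_4=e_4$, and $P$ symmetric and non-negative. Since $0<w_X(0)<1$, the largest eigenvalue of $P$ is $\tau$, and its eigenvectors are orthogonal to $e_4$. Constants may now depend on $X$, but not on the small parameter $\rho$.

Let $H=\rho^{-1/2}$ and $M=\rho^{-2}$. Let $E_0$ be the union of a pillar and a base,
\[
E_0=\{x_4\le H-M\dist(x',X)\}\cup\{x_4\le-H-M(|x'|-2)_+\}.
\]
Let $E$ be the closure of $\bigcup_{j\in\mathbb Z}(\rho O)^jE_0$, and $\Omega=\R^4\setminus E$. Then $\Omega$ is the region above the graph of an $M$-Lipschitz function, and $\rho O\Omega=\Omega$.

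Put $R=c/\rho$. In $B_R$ the set $E$ lies in $\{|x'|\le3\}$, so $\kappa(r)\lesssim r^{-1/4}$. As $\rho\to0$, $E$ converges as required in Lemma \ref{blowup}, the line being the $x_4$-axis.

We check \eqref{J}. A horizontal slice of $E$ consists of copies $\rho^jO^jX$, each thickened by at most $2\rho^{j+3/2}$, and possibly of one ball $\{|x'|\le(2+o(1))\rho^i\}$, which absorbs all copies with $j\ge i$. These pieces lie at well separated scales, and $X$ is smooth with connected complement. Given $r$, we can therefore choose $r'\in[r,Cr]$ such that the shell $\{r'<|x'|<2r',\ x_4>-2r\}$ does not meet $E$. Any $x\in B_r\setminus E$ can be joined, within its slice, to the middle of this shell by a John curve $\Gamma$ of the slice, of length $O(r)$. The slices of $\Omega$ increase with height. Hence $t\mapsto(\Gamma(t),x_4+t)$ is a John curve in $\Omega$, and it can be continued in the shell to a common centre. The union of the cones around these curves is the required John domain.

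\textbf{Step 2} (Crossing one pillar).
For a Stokes flow $u$ in $B_R$, let $N(u)=\Phi(u,R)$, and let $a(u)$ be its mean on $B_{\sqrt R}$. The field $u^+(x)=O^{-1}u(\rho Ox)$ is again a Stokes flow in $B_R$. We claim that, uniformly in $u$ as $\rho\to0$,
\begin{equation}\label{transfer}
N(u^+)\le C_0|a(u)|+o(1)N(u),\qquad|a(u^+)-Pa(u)|\le o(1)N(u).
\end{equation}
The first bound follows from \eqref{neck}, because
\[
N(u^+)=\Phi(u,c)\lesssim\Phi(u,\sqrt R)\lesssim|a(u)|+R^{-1/8}N(u).
\]
For the second, take any sequence with $\rho\to0$, $N(u)=1$, $a(u)\to a$ and $a(u^+)\to a^+$. By Lemma \ref{blowup}, $u\to\calW a$. By \eqref{neck} for $u^+$,
\[
\Phi(u-Oa(u^+),r)\lesssim r^{1/4}+(\rho/r)^{1/4}\qquad(\rho\le r\le c).
\]
Let $\rho\to0$ and then $r\to0$. We obtain $Oa^+=\calW(0)a$, that is, $a^+=Pa$.

\textbf{Step 3} (Iteration).
Let $\Pi$ be the orthogonal projection onto the top eigenspace of $P$, and let $C_1=\max(3C_0,2|B_1|^{1/2})$. Consider the non-zero flows with
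\begin{equation}\label{cone}
|a(u)-\Pi a(u)|\le|\Pi a(u)|,\qquad N(u)\le C_1|\Pi a(u)|.
\end{equation}
The other eigenvalues of $P$ lie in $[0,\tau)$. So for small $\rho$, \eqref{transfer} shows that $u^+$ satisfies \eqref{cone} whenever $u$ does, and that then $|\Pi a(u^+)|\ge\frac{1+\tau}2|\Pi a(u)|$.

It remains to find one such flow. Let $e=(e',0)$ be a unit vector with $\Pi e=e$. Put $u_*=(\frac12\curl(\chi(x')\,e'\times x'),0)$, where $\chi=0$ for $|x'|\le3$ and $\chi=1$ for $|x'|\ge4$. Let $u$ be the Stokes flow in $B_R$ that equals $u_*$ on $\partial B_R$. Its energy is at most that of $u_*$, which is $O(R)$. Hence $\Phi(u-e,R)\lesssim R^{-1/2}$, and $N(u)\to|B_1|^{1/2}$. Taking $r=\eps R$ in \eqref{neck} gives $|a(u)-e|\le C\eps^{1/4}+o(1)$ for each fixed $\eps$. Thus $a(u)\to e$, and \eqref{cone} holds for small $\rho$.

Fix such a $\rho$. The means of $u$ over the balls $B(0,\rho^j\sqrt R)$ grow geometrically with $j$, so $u$ is unbounded near $0$.
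\end{proof}

\section{Comments}

Our first comment concerns the data. Truncate $F$ and $u\otimes u$, and pass to the limit with \eqref{K1} and \eqref{weighted}. This shows that the solutions of Theorem \ref{data} satisfy
\[
\iint u\cdot(\partial_t\phi+\Delta\phi)+(u\otimes u):\nabla\phi\;dxdt=-u_0(\phi(0,\,.\,))
\]
for all solenoidal $\phi\in C_c^\infty([0,\infty)\times\Omega)$. The free evolution satisfies the same identity without the quadratic term. On graph domains, no larger space of data is compatible with the path space.

\begin{Prop}
Let $\Omega$ be a graph domain and $u_0$ a linear functional on $C^\infty_{c,\sigma}(\Omega)$. Suppose that $w\in(\calE_\infty(\Omega))^n$ satisfies $\iint w\cdot(\partial_t\phi+\Delta\phi)=-u_0(\phi(0,\,.\,))$ for all $\phi$ as above. Then $u_0\in BMO_\sigma^{-1}(\Omega)$ and $\norm{u_0}_{BMO^{-1}_\sigma}\lesssim\norm{w}_{\calE_\infty}$.
\end{Prop}

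\begin{proof}
Let $M$ be the Lipschitz constant of the graph. Choose $k\in C_c^\infty(\{y_n>M|y'|\})$ with integral $1$ and vanishing first moments, and write $k_s=s^{-n}k(\cdot/s)$. For $\phi_0\in C^\infty_{c,\sigma}(\Omega)$, the fields $\phi(t)=k_{\sqrt t}*\phi_0$ stay in $C^\infty_{c,\sigma}(\Omega)$ and are $C^1$ in $t\ge0$. We may use $\phi$ as a test field after mollifying in time and cutting off at a large time $T$. The cut-off costs $O(T^{-1/2})$.

Now $(\partial_t+\Delta)\phi=t^{-1/2}\theta_{\sqrt t}*\nabla\phi_0$, where $\theta=\nabla k-\frac12yk$ has integral zero. Tent space duality \cite{CMS} and the area function estimate on the Hardy space $\mathcal H^1$ \cite{FS} give $|u_0(\phi_0)|\lesssim\norm{w}_{\calE_\infty}\norm{\nabla\phi_0}_{\mathcal H^1(\R^n)}$. The Hahn-Banach theorem and $(\mathcal H^1)'=BMO$ provide $F$.
\end{proof}

Our second comment is that local regularity of the boundary is not enough. The bilinear estimate on $\calE_\infty$ fails in the layer $\R^2\times(0,1)$; compare \cite{BvB} for the semigroup there. Indeed, it would imply \eqref{Rinfty}. For $g\in C_c^\infty(\R^2)^2$, take $F=x_3\,(g,0)\otimes e_3$, and let $Lg$ be the horizontal part of $\int_0^1R_1F\,dx_3$. Then $L$ commutes with translations and is bounded for the supremum norm, so its symbol $m(\xi)$ is continuous. From $\div Lg=0$ we get $\xi\cdot m(\xi)=0$, and hence $m(0)=0$. On the other hand $m(\xi)\xi^\perp=\xi^\perp\int_0^1w_\xi$, where $(1+|\xi|^2)w_\xi-w_\xi''=1$ and $w_\xi(0)=w_\xi(1)=0$. This integral has a positive limit as $\xi\to0$, a contradiction.

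Our last comment is on the scope of Theorem \ref{main} (iv). The example is local, so it also yields bounded and exterior domains without \eqref{S}. It rules out the bilinear estimate in $\calE_\infty$. It does not rule out well-posedness for $n\ge4$ in a path space that allows unbounded velocities, and we leave that question open.

\end{document}
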